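# Empirical Bayes under dependence: minimax regret against the full Bayes oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $n$ independent normal observations, not knowing the prior costs only a polylogarithmic amount of total squared error. We determine this cost for correlated observations and for high-dimensional regression, where the Bayes rule for each coordinate uses all the data. Over well-conditioned covariance matrices the minimax regret is $\sqrt n$, up to a factor $\log^2 n$. The upper bound is attained by one hierarchical Bayes estimator and needs no mean-field or high-temperature assumption. The lower bound comes from a first-order phase transition and also holds for i.i.d. Gaussian designs. At most noise levels the same estimator has polylogarithmic regret. We also treat random designs with more parameters than observations, and non-Gaussian micro-data.

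## 1. The problem and previous results

We observe
$$Y=B\theta+Z,\qquad Z\sim N(0,I_m),\qquad \theta_1,\dots,\theta_n\overset{\rm iid}{\sim}\pi ,\tag{1}$$
where $n\ge2$, $B\in\mathbb R^{m\times n}$ is known, and $\pi$ is an unknown law on $[-M,M]$. If $B$ has full column rank, (1) is equivalent to the correlated sequence model
$$X=\theta+N(0,\Sigma),\qquad \Sigma=(B^\top B)^{-1}.\tag{2}$$
An oracle who knows $\pi$ uses $\theta^*=\mathbb E_\pi[\theta\mid Y]$. The regret of an estimator $\tilde\theta$ is
$$\operatorname{Reg}_\pi(\tilde\theta)=\mathbb E|\tilde\theta-\theta|^2-\mathbb E|\theta^*-\theta|^2=\mathbb E|\tilde\theta-\theta^*|^2 .$$
This is a total over $n$ coordinates, so the trivial bound is $O(n)$.

**Independent observations.** For $\Sigma=I$ the minimax regret is polylogarithmic [JZ] and at least of order $(\log n/\log\log n)^2$ [PW]. See [CW, HM] for recent sharp results and [CTHP] for hierarchical Bayes estimators.

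**Dependent observations, separable oracle.** Han and Zhang [HZ] study the nonparametric maximum likelihood estimator (NPMLE) that ignores the correlations. They obtain per-coordinate regret $\operatorname{polylog}(n)/n_*$, where $n_*=n/\|\operatorname{Cor}(\Sigma)\|_{\rm op}$. Chen, Deb and Ignatiadis [CDI] give an extension to approximately normal estimates. Both papers compare with $\mathbb E_\pi[\theta_i\mid X_i]$, and both point out that this is not the Bayes rule. Its own regret can be of order $n$ when the noise is merely correlated in pairs [HZ, Section 2.4].

**Dependent observations, full oracle.** Mukherjee, Sen and Sen [MSS] approximate the oracle posterior in a mean-field regime; see [LD] for parametric priors. Fan, Guan, Shen and Wu [FGSW] obtain regret $o(n)$ for the full-likelihood NPMLE under additional conditions. Fan, Shen, Wang and Wu [FSWW] single out the question of when sublinear regret is possible. I know of no earlier regret rate for general designs, and of no polynomial lower bound for well-conditioned ones.

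## 2. Results

Define a hyperprior $\Pi$ on laws on $[-M,M]$ as follows. Draw $k\ge1$ with probability $2^{-k}$, then $k$ independent uniform atoms, and weights uniformly from the simplex. Let $\hat\theta$ be the posterior mean of $\theta$ in (1) when $\pi\sim\Pi$. All bounds below hold for every fixed $\pi$ on $[-M,M]$.

Put
$$a=M\max_i|Be_i|,\qquad N=n(1+a),\qquad \kappa=(a^2+\log N)\log N .$$
Thus $\kappa=O(\log^2n)$ when the columns of $B$ have bounded norm.

**Theorem 1 (every design).** There is an absolute constant $C$ such that the following hold for every $B$.

(a) $\mathbb E|B(\hat\theta-\theta^*)|^2\le C\kappa\sqrt{\operatorname{rank}B}$.

(b) $\mathbb E|B^+B(\hat\theta-\theta^*)|^2\le C\kappa\|(B^\top B)^+\|_F$, where $+$ denotes the pseudoinverse. In particular, in model (2),
$$\operatorname{Reg}_\pi(\hat\theta)\le C\kappa\|\Sigma\|_F .$$

(c) If $\hat\theta_t,\theta_t^*$ are the two rules for the design $\sqrt t\,B$, then
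$$\int_0^1\mathbb E|B(\hat\theta_t-\theta^*_t)|^2\,dt\le C\kappa .$$

In model (2), $a^2=M^2\max_i(\Sigma^{-1})_{ii}$. Suppose the diagonals of $\Sigma$ and $\Sigma^{-1}$ are bounded. The second condition, which [HZ, CDI] do not need for the separable oracle, says that no noise coordinate is nearly determined by the others. Then $\|\Sigma\|_F\lesssim n/\sqrt{n_*}$ and $\|\Sigma\|_{\rm op}\lesssim n/n_*$. The per-coordinate regret against the full oracle is therefore $O(\log^2n/\sqrt{n_*})$. On average over noise levels it is $O(\log^2 n/n_*)$.

The square root cannot be removed.

**Theorem 2 (lower bound).** There are absolute constants $c,C_0>0$ and $\gamma\in(0,1)$ such that, for all large $n$, there are two laws $\pi_\pm$ on $\{-1,1\}$ with
$$\inf_{\tilde\theta}\max_{\pm}\operatorname{Reg}_{\pi_\pm}(\tilde\theta)\ge c\sqrt n$$
in each of the following models.

(a) Model (2), for some $\Sigma$ with $C_0^{-1}I\preceq\Sigma\preceq C_0I$.

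(b) Model (1) with $m=\lceil\gamma n\rceil$ and i.i.d. $N(0,t_n/n)$ entries of $B$, for some $t_n\in[C_0^{-1},C_0]$. Here the regret is averaged over $B$.

**Corollary.** For fixed $M\ge1$ and all large $n$,
$$c\sqrt n\ \le\ \sup_{C_0^{-1}I\preceq\Sigma\preceq C_0I}\ \inf_{\tilde\theta}\ \sup_\pi\ \operatorname{Reg}_\pi(\tilde\theta)\ \le\ C_M\sqrt n\,\log^2n .$$

When $m<n$, Theorem 1 does not control the error in the kernel of $B$. For random designs we can control it too. Write $|u|_\Gamma^2=u^\top\Gamma u$.

**Theorem 3 (random designs).** Let the rows of $B$ be i.i.d. copies of $b$, with $\mathbb E bb^\top=\Gamma/n$. Assume that $0\prec\Gamma\preceq K I$, that $m\le Kn$, and that $\|b^\top u\|_{\psi_2}\le K|u|_\Gamma/\sqrt n$ for all $u$. Let $R_m=\mathbb E|\hat\theta-\theta^*|_\Gamma^2$. With $c,C>0$ depending only on $K,M$:

(a) If $b\sim N(0,\Gamma/n)$, then $R_m\le Cn\log^2n/\sqrt m$.

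(b) In general, $R_m\le Cn(\log^2n/\sqrt m)^c$.

(c) In general, $\frac1n\sum_{m\le Kn}R_m\le C\log^2n$.

For $m=\lceil\gamma n\rceil$, part (a) matches Theorem 2(b) up to $\log^2n$.

Finally, consider the "linear measurements" model of [CDI]:
$$X=\theta+\sum_jc_j\xi_j,\qquad \Sigma=\sum_jc_jc_j^\top\succ0 .\tag{3}$$
The vectors $c_j\in\mathbb R^n$ are known. The $\xi_j$ are independent of each other and of $\theta$, with mean $0$, variance $1$ and unknown laws. We assume the Poincaré inequality $\operatorname{Var}\psi(\xi_j)\le C_P\mathbb E\psi'(\xi_j)^2$, which is weaker than the log-Sobolev assumption of [CDI].

Define leverages and an effective micro-sample size by
$$h_j=c_j^\top\Sigma^{-1}c_j,\qquad \frac1J=\frac1n\sum_jh_j^2\le1 .$$
For independent sample means, $J$ is the harmonic mean of the sample sizes, as in [CDI]. In general it differs from their $J_A$, which measures only marginal normality.

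Let $\operatorname{mmse}_\pi(\Sigma)=\mathbb E|\theta^*-\theta|^2$ in model (2), and let $\Lambda=\|\Sigma\|_{\rm op}$. For $\delta\in(0,1]$, set
$$\Sigma_s=\big((1+\delta)^{-1}\Sigma^{-1}-sI\big)^{-1},\qquad 0\le s\le s_1:=\delta/(6\Lambda).$$
Define $\hat\theta^\delta$ by drawing $s$ uniformly, adding $N(0,\Sigma_s-\Sigma)$ noise to $X$, and applying $\hat\theta$ as if the total noise were $N(0,\Sigma_s)$.

**Theorem 4 (non-Gaussian noise).** In model (3), with $C$ depending only on $C_P$ and an upper bound for $a$,
$$\frac1n\mathbb E|\hat\theta^\delta-\theta|^2\le\frac1n\operatorname{mmse}_\pi\big((1+2\delta)\Sigma\big)+\frac{C\Lambda}{\delta}\Big(\frac1{\sqrt J}+\frac{\log^2n}{n}\Big).$$

For bounded $a$ and $\Lambda$, the error term vanishes whenever $J\to\infty$, however slowly, provided $\delta\to0$ slowly enough. The inflation of $\Sigma$ is harmless at most noise levels. Indeed, $g(v)=\operatorname{mmse}_\pi(v\Sigma)/n$ is nondecreasing and lies in $[0,M^2]$, so
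$$\int_1^2[g((1+2\delta)v)-g(v)]\,\frac{dv}v\le2M^2\delta .$$

### Standard tools

We use Tweedie's formula, Fano's inequality, the Gaussian Poincaré and log-Sobolev inequalities, and the following facts.

**(F1) Entropy inequality.** For $\lambda>0$, $\lambda\mathbb E_PT\le \mathrm{KL}(P\|Q)+\log\mathbb E_Qe^{\lambda T}$. In particular, if $\log\mathbb E_Qe^{\lambda T}\le\lambda^2v/(1-c\lambda)$ for $0<\lambda<1/c$, then $\mathbb E_PT\le2\sqrt{v\,\mathrm{KL}}+c\,\mathrm{KL}$.

**(F2) De Bruijn's identity for relative entropy** [V]. If two Gaussian convolutions $p_s,q_s$ both solve $\partial_su=\frac12\operatorname{tr}(V_s\nabla^2u)$, then
$$\partial_s\mathrm{KL}(p_s\|q_s)=-\tfrac12\int p_s\,|\nabla\log(p_s/q_s)|^2_{V_s}.$$
For $Y_t=\sqrt t\,x+Z$ and two compactly supported priors $P,Q$ on $x$, this becomes
$$\partial_t\mathrm{KL}(P_{Y_t}\|Q_{Y_t})=\tfrac12\mathbb E_P\big|\mathbb E_P[x\mid Y_t]-\mathbb E_Q[x\mid Y_t]\big|^2 .$$

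**(F3)** [LNP, Proposition 3.1]. Let $\zeta$ be a centered random vector and $\mathcal S$ a random matrix with $\mathbb E\langle\zeta,\psi(\zeta)\rangle=\mathbb E\langle\mathcal S,\nabla\psi(\zeta)\rangle$ for all smooth test fields $\psi$. Then $W_2^2(\zeta,N(0,I))\le\mathbb E\|\mathcal S-I\|_F^2$.

## 3. Proof of Theorem 1

By (F2), relative entropy controls the regret integrated over noise levels. The first lemma controls the regret at a single noise level, for arbitrary priors on $\mathbb R^m$.

**Lemma 1.** Let $P,Q$ be compactly supported laws on $\mathbb R^m$, and let $p,q$ be the densities of their convolutions with $N(0,I)$. Let $Y=x+Z$ with $x\sim P$. Put $f=\log(p/q)$ and $D=\mathbb Ef(Y)$. For every $W\succeq0$,
$$\mathbb E\big|\mathbb E_P[x\mid Y]-\mathbb E_Q[x\mid Y]\big|_W^2\le\|W\|_F\Big(\sqrt{2\operatorname{Var}f(Y)}+2\sqrt D\Big)+2\|W\|_{\rm op}D .$$

*Proof.* Let $s_p=\nabla\log p$, $s_q=\nabla\log q$ and $\mathcal L=\operatorname{tr}(W\nabla^2)$. By Tweedie's formula, the left side is $\mathbb E|\nabla f|_W^2$.

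We integrate by parts, as in score matching [H]. There are no boundary terms, because $p$ has Gaussian tails and the other factors grow polynomially. Since $\mathcal Lq/q=\mathcal L\log q+|s_q|_W^2$,
$$\int p\,\frac{\mathcal Lq}{q}=\int p\,\langle s_q-s_p,s_q\rangle_W,\qquad-\int f\,\mathcal Lp=\int p\,\langle s_p-s_q,s_p\rangle_W .$$
Adding these gives
$$\mathbb E|\nabla f|_W^2=\int p\,\frac{\mathcal Lq}q-\int f\,\mathcal Lp .\tag{4}$$

The standard normal density $\phi$ satisfies $\mathcal L\phi=T\phi$, where $T(z)=z^\top Wz-\operatorname{tr}W$. Given $Y$, draw $x'$ from the posterior under $Q$. Then (4) reads
$$\mathbb E|\nabla f|_W^2=\mathbb E\,T(Y-x')-\mathbb E[T(Z)f(Y)] .\tag{5}$$
The variable $T(Z)$ has mean zero and variance $2\|W\|_F^2$. Cauchy–Schwarz therefore bounds the second term by $\|W\|_F\sqrt{2\operatorname{Var}f}$.

For the first term, compare the law of $(x',Y)$ with the law under which $x'\sim Q$ and $Y-x'$ is independent standard normal. The conditional laws of $x'$ given $Y$ agree, so the relative entropy between the two is $D$. Moreover,
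$$\log\mathbb Ee^{\lambda T(Z)}\le\frac{\lambda^2\|W\|_F^2}{1-2\lambda\|W\|_{\rm op}} .$$
By (F1), $\mathbb ET(Y-x')\le2\|W\|_F\sqrt D+2\|W\|_{\rm op}D$. ∎

Let $p_\pi$ be the density of $Y$ in (1), and let $q=\int p_{\pi'}\,\Pi(d\pi')$. The next lemma combines Barron's prior-mass argument [B] with moment matching, as in [WY]. Replacing one coordinate at a time makes the bound depend on $B$ only through its column norms.

**Lemma 2.** For $f=\log(p_\pi/q)$ and $Y\sim p_\pi$, we have $\mathbb Ef(Y)^2\le C\kappa^2$.

*Proof.* Replace the laws of $\theta_1,\dots,\theta_n$ by $\pi'$ one at a time. At step $i$, $Y$ is $\theta_iBe_i+Z$ plus an independent vector. Hence
$$\mathrm{TV}(p_\pi,p_{\pi'})\le\sum_{i=1}^n\mathrm{TV}\big(|Be_i|u+z,\ |Be_i|u'+z\big),\tag{6}$$
where $u\sim\pi$, $u'\sim\pi'$ and $z\sim N(0,1)$.

Put
$$\varepsilon=N^{-8},\qquad \rho=\frac{\varepsilon}{2N},\qquad k=\lceil4ea^2+\log_2(4n/\varepsilon)\rceil .$$
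By Carathéodory's theorem, some $\pi'$ with at most $k$ atoms in $[-M,M]$ has the same first $k-1$ moments as $\pi$. For a bounded variable $U$, the density of $U+z$ relative to $N(0,1)$ has the Hermite expansion $\sum_j\mathbb E[U^j]\mathrm{He}_j/j!$. By Cauchy–Schwarz and $j!\ge(j/e)^j$, each term in (6) is then at most
$$\Big(\sum_{j\ge k}a^{2j}/j!\Big)^{1/2}\le2^{1-k}.$$

Now move each atom by at most $\rho M$, and replace the weight vector $w$ by $(1-\rho)w+\rho w'$ for any probability vector $w'$. Each term in (6) increases by at most $(1+a)\rho$. All the resulting priors therefore satisfy $\mathrm{TV}(p_\pi,p_{\pi'})\le\varepsilon$. Their $\Pi$-mass is at least
$$2^{-k}(\rho/2)^k\rho^{k-1}\ge e^{-C\kappa}.$$
Consequently $q\ge e^{-C\kappa}q_0$ for a density $q_0$ with $\mathrm{TV}(p_\pi,q_0)\le\varepsilon$.

The event $E=\{p_\pi(Y)>2q_0(Y)\}$ has probability at most $2\varepsilon$, and $f\le C\kappa+\log2$ outside $E$. Since $|B\theta|\le N$ on $[-M,M]^n$, we always have $|f(y)|\le2N|BB^+y|+N^2$. Thus $\mathbb Ef^4\le CN^8$, and Cauchy–Schwarz gives $\mathbb E[f^2\mathbf 1_E]\le C$. Finally, $\mathbb Ee^{-f}=1$ gives $\mathbb P(f<-u)\le e^{-u}$, which controls the negative part. ∎

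To prove Theorem 1, apply Lemma 1 to the true and hierarchical laws of $x=B\theta$. By Lemma 2, the bound is at most $C\kappa\|W\|_F$. Take $W=BB^+$ for (a) and $W=(B^+)^\top B^+$ for (b). By (F2), the integral in (c) equals $2\,\mathrm{KL}(p_\pi\|q)\le C\kappa$. ∎

## 4. Proof of Theorem 2

Regression with $\pm1$ coefficients and few observations is known to have a first-order phase transition [T, RP]. We show directly that the transition takes place in a window of width $O(n^{-1/2})$. Across this window, the information that the data carry about the prior increases by a constant. By (F2), the regret is proportional to the derivative of this information.

**Setup.** Let $H$ be the binary entropy in nats. Fix $\beta=1/500$, so that $H(\beta)<1/50$, and put $\varepsilon=\beta/10$. For a sufficiently small absolute constant $\gamma$, put
$$t_0=e^{1/(11\gamma)},\qquad t_1=e^{2/\gamma}/\beta,\qquad\alpha=e^{-3/\gamma},\qquad\eta=\beta\gamma e^{-2/\gamma}.$$
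We may assume $\alpha\le\varepsilon$ and $80\alpha\le\eta\varepsilon/8$.

Let $k=\lceil\gamma n\rceil$, and let $\Xi$ be a $k\times n$ matrix with i.i.d. $N(0,1/n)$ entries. Fix $\lambda\in\{0,1/(20t_0)\}$. We observe $\Xi$ and
$$Y_t=\sqrt t\,A\theta+Z,\qquad A=\begin{pmatrix}\sqrt\lambda\,I_n\\ \Xi\end{pmatrix},\qquad Z=\begin{pmatrix}Z_1\\Z_2\end{pmatrix},\qquad t\in[t_0,t_1].$$
The standard bound $\mathbb P(\|\Xi\|_{\rm op}>2+u)\le e^{-nu^2/2}$ shows that $\|A\|_{\rm op}$ has bounded moments, with $\mathbb E\|A\|_{\rm op}^2\le10$ for large $n$. All $o(1)$ terms below are uniform in $t$.

In Steps 1–4, $\theta$ is uniform on $\{\pm1\}^n$. For a candidate $\theta'$, write $v=\theta'-\theta$, and let $d=|v|^2/(4n)$ be the normalized Hamming distance. The posterior weight of $\theta'$ is proportional to $e^{\Omega(v)}$, where
$$\Omega(v)=\sqrt t\,Z^\top Av-t|Av|^2/2 .$$
Divide the candidates into three regions:
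$$\mathcal N=\{d\le\alpha\},\qquad \mathcal M=\{\alpha<d<\beta\},\qquad \mathcal F=\{d\ge\beta\}.$$
Write $w_{\mathcal I}$ for the posterior mass of a region $\mathcal I$. Write $\langle\cdot\rangle$ for the posterior average, and $\langle\cdot\rangle_{\mathcal I}$ for this average conditioned on $\mathcal I$. Let $\omega(t)=\mathbb Ew_{\mathcal F}$, a continuous function of $t$.

**Step 1: first-moment estimates.** We claim that
$$\mathbb Ew_{\mathcal M}=o(1),\qquad\omega(t_1)=o(1),\qquad\omega(t)\ge3/4\ \text{ for }t\le2t_0,\tag{7}$$
and that
$$\mathbb P\big(|Av|^2\ge\eta n\text{ for all }v\in\mathcal F\big)=1-o(1).\tag{8}$$

Since $\Omega(0)=0$, the posterior mass of $v$ is at most $\min(1,e^{\Omega(v)})\le e^{\Omega(v)/2}$. The expectation of this bound is $\mathbb Ee^{-t|Av|^2/8}\le(1+td)^{-k/2}$. So the expected mass at distance $d$ is at most
$$\exp\big(-n[\tfrac\gamma2\log(1+td)-H(d)]\big).$$
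Put $d_0=e^{-1/(22\gamma)}$. For $d_0\le d\le\beta$, the bracket is at least $1/44-1/50$. For $\alpha\le d\le d_0$, use concavity of the logarithm and $H(d)\le d\log(e/d)$. The bracket is then at least
$$d\big[(44d_0)^{-1}-1-3/\gamma\big]\ge\alpha$$
for small $\gamma$. This proves the first claim in (7).

The second claim follows from $\omega(t_1)\le2^n(1+t_1\beta)^{-k/2}\le(2/e)^n$.

For $t\le2t_0$, the Gaussian capacity bound gives
$$I(\theta;Y_t,\Xi)\le\tfrac k2\log(1+t)+\tfrac12n\lambda t\le n/10+O(1).$$
Fano's inequality, applied to a posterior sample, gives the third claim:
$$1-\omega(t)\le\frac{n/10+O(1)}{n(\log2-H(\beta))}\le\frac14 .$$

For (8), note that $|\Xi v|^2\sim4d\chi_k^2$ and $\mathbb P(\chi^2_k\le xk)\le(ex)^{k/2}$. Each $v\in\mathcal F$ therefore violates the bound with probability at most $e^{-n}$. There are at most $2^n$ such $v$.

**Step 2: the log-odds between the two phases.** Let $\Delta_t=\log(w_{\mathcal N}/w_{\mathcal F})$ and $g(t)=\mathbb E\Delta_t$. We show that
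$$\operatorname{Var}\Delta_t\le Cn,\qquad\text{and}\qquad g'(t)\ge\eta\varepsilon n/8\ \text{ whenever }\omega(t)\ge\varepsilon .\tag{9}$$

The law of $\Delta_t$ given $\theta$ does not depend on $\theta$. To see this, multiply the $i$th column of $\Xi$ and the $i$th entry of $Z_1$ by $\theta_i$, for each $i$. The gradient of $\Omega(v)$ in the standard Gaussian variables $(Z,\sqrt n\,\Xi)$ has squared norm at most
$$4tn\|A\|_{\rm op}^2+4t\big(|Z_2|+2\sqrt{tn}\,\|\Xi\|_{\rm op}\big)^2,$$
uniformly in $v$. This has expectation $O(n)$. The gradient of $\Delta_t$ is a difference of two averages of such gradients, so the Gaussian Poincaré inequality gives the variance bound.

For each region $\mathcal I$, Gaussian integration by parts in $Z$ gives
$$\frac d{dt}\mathbb E\log\sum_{v\in\mathcal I}e^{\Omega(v)}
=\mathbb E\Big\langle\frac{Z^\top Av}{2\sqrt t}-\frac{|Av|^2}2\Big\rangle_{\mathcal I}
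=-\tfrac12\mathbb E|A\langle v\rangle_{\mathcal I}|^2 .$$
Hence
$$2g'=\mathbb E|A\langle v\rangle_{\mathcal F}|^2-\mathbb E|A\langle v\rangle_{\mathcal N}|^2 .$$
The last expectation is at most $40\alpha n$. To bound the first from below, use convexity:
$$|A\langle v\rangle|^2\le|A\langle v\rangle_{\mathcal F}|^2+|A\langle v\rangle_{\mathcal N}|^2+4n\|A\|^2_{\rm op}w_{\mathcal M}.$$
The final term has expectation $o(n)$, by (7) and Cauchy–Schwarz. Given the data, $\theta$ and a posterior sample are i.i.d. Therefore, by (8),
$$\mathbb E|A\langle v\rangle|^2=\tfrac12\mathbb E\langle|Av|^2\rangle\ge\tfrac12\eta n\,(\omega(t)-o(1)).$$
Altogether $2g'(t)\ge n(\eta\omega(t)/2-80\alpha-o(1))$, which proves (9).

**Step 3: the window.** We have $w_{\mathcal F}\le\min(1,e^{-\Delta_t})$ and $w_{\mathcal N}\le\min(1,e^{\Delta_t})$. By Chebyshev's inequality, there is a constant $L$ such that, for large $n$,
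$$g(t)\ge L\sqrt n\ \Rightarrow\ \omega(t)<\varepsilon,\qquad g(t)\le-L\sqrt n\ \Rightarrow\ \mathbb Ew_{\mathcal N}<\varepsilon .$$
Let $t_+$ be the first $t\ge t_0$ with $\omega(t)=\varepsilon$. By (7), it exists and exceeds $2t_0$. Then $g(t_+)<L\sqrt n$, and the derivative bound in (9) holds throughout $[t_0,t_+]$. Put
$$t_-=t_+-\frac{16L}{\eta\varepsilon\sqrt n}.$$
For large $n$ we have $t_-\ge t_0$ and $g(t_-)\le-L\sqrt n$. It follows that
$$\mathbb E\langle d\rangle\ge\beta(1-\varepsilon)-o(1)\ \text{ at }t_-,\qquad \mathbb E\langle d\rangle\le\alpha+\varepsilon+o(1)\ \text{ at }t_+ .\tag{10}$$

**Step 4: the Fisher information about the prior jumps.** Let $S(\theta)=n^{-1/2}\sum_i\theta_i$. With $\theta'$ a posterior sample, put
$$V(t)=\mathbb E\big[\langle S\rangle^2\big]=\mathbb E[S(\theta)S(\theta')].$$
Flipping the signs of $\theta_i$, $\theta_i'$, the $i$th column of $\Xi$ and the $i$th entry of $Z_1$ preserves the joint law. So $\mathbb E\theta_i\theta_j'=0$ for $i\ne j$, and $V(t)=1-2\mathbb E\langle d\rangle$. By (10),
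$$V(t_+)-V(t_-)\ge\beta .\tag{11}$$

**Step 5: two priors.** For $h\in(0,1]$, let $\pi_\pm(u)\propto e^{\pm hu/\sqrt n}$ on $\{\pm1\}$. Let $U$ be a uniform sign, and draw $\theta\sim\pi_U^{\otimes n}$. Let $\mathsf I(t)$ be the mutual information between $U$ and $(Y_t,\Xi)$.

Relative to the uniform-prior model, the data have density $\langle e^{\pm hS}\rangle/z_h$ under $\pi_\pm$, where $z_h=\cosh^n(h/\sqrt n)=1+O(h^2)$. Write $\mathsf c=\langle\cosh hS\rangle\ge1$ and $\mathsf s=\langle\sinh hS\rangle$. With expectation under the uniform-prior model,
$$z_h\mathsf I(t)=\mathbb E[\mathsf c\,j(\mathsf s/\mathsf c)],\qquad j(x)=\tfrac{1+x}2\log(1+x)+\tfrac{1-x}2\log(1-x).$$
Since $x^2/2\le j(x)\le x^2/2+x^4$ on $[-1,1]$,
$$\tfrac12\mathsf s^2-\tfrac12\mathsf s^2(\mathsf c-1)\le\mathsf c\,j(\mathsf s/\mathsf c)\le\tfrac12\mathsf s^2+\mathsf s^4 .$$
The variable $S$ is 1-sub-Gaussian. By Jensen's inequality, $\|\mathsf s-h\langle S\rangle\|_4=O(h^3)$ and $\|\mathsf c-1\|_2=O(h^2)$, with absolute constants. Thus
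$$\mathsf I(t)=\tfrac12h^2V(t)+O(h^4)$$
uniformly in $n$ and $t$.

Fix a small absolute $h$. By (11), $\mathsf I(t_+)-\mathsf I(t_-)\ge h^2\beta/4$. So $\mathsf I'(t_n)\ge c\sqrt n$ for some $t_n\in[t_-,t_+]$.

Let $\theta^*_\pm$ be the two oracles at $t_n$, and let $\bar\theta=\mathbb E[\theta_U^*\mid Y_{t_n},\Xi]$. Now $\mathsf I$ is the average relative entropy of the two data laws from their mixture. So (F2) gives
$$\mathbb E|A(\theta_U^*-\bar\theta)|^2=2\mathsf I'(t_n)\ge2c\sqrt n .$$
The event $\|\Xi\|_{\rm op}>3$ contributes $o(1)$ to the left side. Hence
$$\mathbb E\big[|\theta^*_U-\bar\theta|^2\,\mathbf 1\{\|\Xi\|_{\rm op}\le3\}\big]\ge c'\sqrt n .$$

For each $\Xi$, the estimator $\bar\theta$ minimizes the average of the two regrets. Taking $\lambda=0$ proves (b). For (a), take $\lambda=1/(20t_0)$ and fix a realization with $\|\Xi\|_{\rm op}\le3$ whose conditional average regret is at least $c'\sqrt n$. The eigenvalues of $\Sigma^{-1}=t_nA^\top A$ then lie in $[1/20,10t_1]$. ∎

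## 5. Proof of Theorem 3

Each squared column norm is a sum of $O(n)$ independent sub-exponential variables of scale $O(1/n)$. By Bernstein's inequality and a union bound, $a$ has bounded moments of every order. Lemma 2, applied conditionally on $B$, gives $\|f\|_2\le C\log^2n$. Below, $P$ and $Q$ denote the true and hierarchical models.

**(a)** Write $B=G\Gamma^{1/2}/\sqrt n$ with $G$ standard Gaussian. Put $x=\Gamma^{1/2}\theta/\sqrt n$, so that $|x|\le C$, and put $r=Y-Gx$. We repeat the proof of Lemma 1, differentiating in the design instead of the response.

The likelihood is $\ell=\phi(r)$, relative to Gaussian measure in $G$ and Lebesgue measure in $Y$. The operator $\mathcal L=\Delta_G-\langle G,\nabla_G\rangle$ is symmetric for this measure. So (4) holds with $\mathbb E\|\nabla_Gf\|_F^2$ on the left. Direct calculation gives
$$\nabla_G\ell/\ell=rx^\top,\qquad T:=\mathcal L\ell/\ell=|x|^2(|r|^2-m)-r^\top Gx .$$
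In either model, conditionally on $x$, $T$ is a sum of $m$ independent centered variables with bounded sub-exponential norms. We bound the two terms as in (5), using (F1) and Cauchy–Schwarz. With $D=\mathbb Ef$, this gives
$$\mathbb E\|\nabla_Gf\|_F^2\le C\big(\sqrt{mD}+D+\sqrt m\,\|f\|_2\big)\le C\sqrt m\log^2n .\tag{12}$$

Let $U=Y^\top r-m=|r|^2-m+r^\top Gx$, another sum of the same type. Write $\langle\cdot\rangle_P$ and $\langle\cdot\rangle_Q$ for the two posterior averages. Since $\nabla_Gf=\langle rx^\top\rangle_P-\langle rx^\top\rangle_Q$,
$$m(\langle x\rangle_P-\langle x\rangle_Q)=(\nabla_Gf)^\top Y-\langle Ux\rangle_P+\langle Ux\rangle_Q .\tag{13}$$
The middle term satisfies $\mathbb E|\langle Ux\rangle_P|^2\le Cm$.

For the last term, put $F=\log\langle e^{|U|/(C\sqrt m)}\rangle_Q\ge0$. For large $C$, we have $\mathbb E_Pe^{F-f}=\mathbb E_Qe^F\le2$. Hence $\mathbb E_PF^2\le C(1+\|f\|_2^2)$. Jensen's inequality now gives $\mathbb E_P|\langle Ux\rangle_Q|^2\le Cm\log^4n$.

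Finally, $|Y|^2\le Cm$ except with probability $e^{-m}$. By (12) and (13),
$$\frac{R_m}n=\mathbb E|\langle x\rangle_P-\langle x\rangle_Q|^2\le C\Big(\frac{\log^2n}{\sqrt m}+\frac{\log^4n}m+e^{-m}\Big).$$
Since also $R_m/n\le C$, this proves (a).

**(b)** Condition on the first $m$ observations, and put $\Delta=\theta^*-\hat\theta$. For a new row $b$, let $p_b,q_b$ be the two predictive densities of the response. Their means differ by $b^\top\Delta$. Let
$$I_b=\int p_b\,\big((\log(p_b/q_b))'\big)^2 .$$
The derivative here is the last coordinate of $\nabla_Yf$ in the model with $m+1$ observations. By exchangeability and Theorem 1(a),
$$\mathbb EI_b\le C\log^2n/\sqrt m .\tag{14}$$

Call $b$ *good* if both posterior averages of $\exp((b^\top\theta)^2/(K^3M^2))$ are at most $L$. By Markov's inequality, $b$ is bad with probability at most $4/L$. Choose $L$ to be a large constant. By Cauchy–Schwarz and sub-Gaussianity, bad rows then contribute at most half of $\mathbb E_b(b^\top\Delta)^2=|\Delta|_\Gamma^2/n$.

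For good $b$, we have $p_b(y)\ge ce^{-y^2}$, and both densities have mass at most $Ce^{-c\tau^2}$ outside $[-\tau,\tau]$. By Cauchy–Schwarz, the oscillation of $\log(p_b/q_b)$ on that interval is at most $C(\tau e^{\tau^2}I_b)^{1/2}$. The total variation distance between the two laws conditioned on the interval is at most this oscillation. Hence
$$\mathrm{TV}(p_b,q_b)\le C(\tau e^{\tau^2}I_b)^{1/2}+Ce^{-c\tau^2}.$$
Taking $\tau^2=\frac12\log(1/I_b)$ gives $\mathrm{TV}(p_b,q_b)\le CI_b^{c}$ for some $c\in(0,1)$. This bound is trivial when $I_b\ge1$.

Both laws have bounded second moments, so $(b^\top\Delta)^2\le C\,\mathrm{TV}(p_b,q_b)$ for good $b$. Thus $|\Delta|_\Gamma^2/n\le C\,\mathbb E_bI_b^c$. Jensen's inequality and (14) prove (b).

**(c)** Keep the notation of (b), and let $|u|_\Gamma^2=n$. Under the $Q$-predictive law of $(b,y)$, the variable $y\,b^\top u$ has bounded sub-exponential norm. Its means under the two predictive laws differ by $u^\top\Gamma\Delta/n$.

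Apply (F1), maximize over $u$, and use $|\Delta|_\Gamma^2\le Cn$. This gives
$$|\Delta|_\Gamma^2/n\le C\,\mathbb E_b\mathrm{KL}(p_b\|q_b).$$
By the chain rule and Lemma 2, the expectations of the right side sum over $m\le Kn$ to $O(\log^2n)$. ∎

## 6. Proof of Theorem 4

We have $(1+\delta)\Sigma\preceq\Sigma_s\preceq(1+2\delta)\Sigma$ and $\partial_s\Sigma_s=\Sigma_s^2$. Also $M^2\le a^2\Lambda$. We may assume $\delta\ge J^{-1/2}$, since otherwise the trivial bound $4M^2$ suffices.

Let $C_s=\Sigma_s-\Sigma\succeq\delta\Sigma$, and let $g_s\sim N(0,C_s)$ be the added noise. Put $X_s=X+g_s$ and $\zeta_s=X_s-\theta$. Let $\nu_s$ be the density of $\zeta_s$.

**Step 1: the noise is close to Gaussian.** We use Stein kernels, following [CFP, LNP]. The Poincaré inequality gives $|\mathbb E\xi_j\psi(\xi_j)|\le\sqrt{C_P}\,\|\psi'(\xi_j)\|_2$. By the Riesz representation theorem, there is a function $\tau_j$ of $\xi_j$ with
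$$\mathbb E\xi_j\psi(\xi_j)=\mathbb E\tau_j\psi'(\xi_j),\qquad\mathbb E\tau_j=1,\qquad\mathbb E\tau_j^2\le C_P .$$
Put $\mathcal E=\sum_j(\tau_j-1)c_jc_j^\top$. For smooth test fields $\psi$,
$$\mathbb E\langle\zeta_s,\psi(\zeta_s)\rangle-\mathbb E\langle\Sigma_s,\nabla\psi(\zeta_s)\rangle=\mathbb E\langle\mathcal E,\nabla\psi(\zeta_s)\rangle=\mathbb E\langle\mathcal EC_s^{-1}g_s,\psi(\zeta_s)\rangle .\tag{15}$$
The first equality, (F3) and independence of the $\tau_j$ give
$$W_2^2\big(\Sigma_s^{-1/2}\zeta_s,N(0,I)\big)\le C_P\sum_jh_j^2=C_Pn/J .\tag{16}$$

Let $\rho_s=\zeta_s+\Sigma_s\nabla\log\nu_s(\zeta_s)$. By (15), $\rho_s=\mathbb E[\mathcal EC_s^{-1}g_s\mid\zeta_s]$. Therefore
$$\mathbb E|\Sigma_s^{-1/2}\rho_s|^2\le C_P\sum_j(c_j^\top\Sigma_s^{-1}c_j)(c_j^\top C_s^{-1}c_j)\le\frac{C_Pn}{J\delta}.\tag{17}$$
The left side is a relative Fisher information. By the Gaussian log-Sobolev inequality, $\mathrm{KL}(\nu_s\|N(0,\Sigma_s))\le C_Pn/(2J\delta)\le Cn/\sqrt J$.

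**Step 2: the risk is nearly an entropy derivative.** Let $Q$ be the hierarchical prior on $\theta$, and let $q_s$ be the density of $Q*N(0,\Sigma_s)$. At level $s$ the estimator is $\hat\theta_s=X_s+\Sigma_s\nabla\log q_s(X_s)$. Hence
$$\hat\theta_s-\theta-\rho_s=\Sigma_s\big(\nabla\log q_s(X_s)-\nabla\log\nu_s(\zeta_s)\big).$$
Put $\Psi(s)=\mathbb E_\theta\mathrm{KL}(\nu_s(\cdot-\theta)\|q_s)$. By (F2),
$$\mathbb E|\hat\theta_s-\theta-\rho_s|^2=-2\Psi'(s).\tag{18}$$

Let $X_s^G$ and $\Psi^G$ be the same objects with exactly Gaussian noise. Then
$$\Psi^G(s)=I(\theta;X_s^G)+\mathrm{KL}(\mathrm{Law}(X_s^G)\|q_s).$$
The first term is at most $na^2/2$, and by (F2) its derivative is $-\frac12\operatorname{mmse}_\pi(\Sigma_s)$. The second term lies in $[0,C\kappa]$ by Lemma 2. So $\Psi^G\le Cn$, and
$$\Psi^G(0)-\Psi^G(s_1)\le\tfrac{s_1}2\operatorname{mmse}_\pi((1+2\delta)\Sigma)+C\kappa .\tag{19}$$

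**Step 3: comparing $\Psi$ with $\Psi^G$.** Write $w=\Sigma_s^{-1/2}(x-\theta')$, and define $u_s\ge0$ by
$$e^{-u_s(x)^2/2}=\int e^{-|w|^2/2}\,Q(d\theta').$$
Since $\zeta_s$ is centered with covariance $\Sigma_s$,
$$\Psi(s)=\mathrm{KL}(\nu_s\|N(0,\Sigma_s))+\tfrac12\mathbb Eu_s(X_s)^2-\tfrac n2,\qquad\Psi^G(s)=\tfrac12\mathbb Eu_s(X_s^G)^2-\tfrac n2 .$$

In the coordinates $\Sigma_s^{-1/2}x$, the gradient of $u_s^2/2$ is the posterior mean $\langle w\rangle$. As in [JZ], Jensen's inequality gives
$$e^{|\langle w\rangle|^2/2}\le\langle e^{|w|^2/2}\rangle=e^{u_s^2/2}.$$
Thus $u_s$ is 1-Lipschitz in these coordinates. By (16), the $L^2$ norms of $u_s(X_s)$ and $u_s(X_s^G)$ differ by at most $\sqrt{C_Pn/J}$. The second norm is $O(\sqrt n)$. Together with Step 1, this gives
$$|\Psi(s)-\Psi^G(s)|\le Cn/\sqrt J .\tag{20}$$

Average (18) over $s$, and use (19) and (20):
$$\frac1{s_1}\int_0^{s_1}\mathbb E|\hat\theta_s-\theta-\rho_s|^2ds\le\operatorname{mmse}_\pi((1+2\delta)\Sigma)+\frac{C\Lambda}\delta\Big(\kappa+\frac n{\sqrt J}\Big).$$
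Finally, $|\hat\theta_s-\theta|^2\le|\hat\theta_s-\theta-\rho_s|^2+4M\sqrt n\,|\rho_s|$. By (17), the last term has expectation at most $CMn\sqrt{\Lambda/(J\delta)}\le C\Lambda n/(\delta\sqrt J)$. Dividing by $n$ completes the proof. ∎

## 7. What remains open

The upper and lower bounds differ by $\log^2n$. The results are statistical: no polynomial-time algorithm is claimed for $\hat\theta$, or for the oracle itself. I do not know whether the plug-in NPMLE attains these rates, or whether the inflation in Theorem 4 can be removed. For deterministic singular designs, the error in the kernel of $B$ is not controlled here. Some identifiability condition is needed there, as $B=0$ shows.
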